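# Weil–Petersson geodesics do not backtrack

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, on every surface of finite type, Weil–Petersson geodesics project to uniform unparametrized quasi-geodesics in the curve graph of every non-annular subsurface. We then show that a large subsurface coefficient, annular or not, forces the boundary of the subsurface to become short along the geodesic. This proves the filling conjecture of Brock, Masur and Minsky, and the half of their short curve conjecture that had not been disproved. We also decompose the CAT(0) boundary in every complexity, and show that any two distinct minimal filling laminations are the ends of a Weil–Petersson geodesic.

## 1. Introduction

Let $S$ be a connected orientable surface of finite type, of complexity $\xi=3(\text{genus})-3+(\text{punctures})\ge1$. Let $\mathcal T$ be its Teichmüller space, and let $X=X(S)$ be the completion of $\mathcal T$ in the Weil–Petersson (WP) metric $d$. A *domain* is a connected essential subsurface of complexity at least one, possibly $S$ itself. For a domain or annulus $Y$, we write $\pi_Y$ for the projection to the curve graph $\mathcal C(Y)$, and $d_Y$ for the distance between projections.

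Brock [Br] proved that $X$ is quasi-isometric to the pants graph, whose geometry is described by the Masur–Minsky hierarchies [MM2]. The question behind the work of Brock and Masur [BM], and its sequels with Minsky [BMM1, BMM2], is whether WP *geodesics* follow these combinatorics. Teichmüller geodesics do, by Rafi [Ra1, Ra2]. Coarse geometry alone cannot decide such a question: word geodesics in a mapping class group can backtrack in the curve graph [RV].

### Previous results

The known results restrict either the surface or the geodesic.

- For $\xi\le2$ the space $X$ is hyperbolic [BF]. For $\xi=3$, Brock and Masur [BM] proved relative hyperbolicity, and used it to control geodesics and describe the CAT(0) boundary. They also showed that relative hyperbolicity fails for $\xi\ge4$.
- Brock, Masur and Minsky proved an ending lamination theorem and visibility for *recurrent* rays [BMM1]. They proved fellow travelling with hierarchies when the proper non-annular coefficients are *bounded* [BMM2].
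- Modami [Mo] proved fellow travelling, and a short curve theorem, for *narrow* end invariants. This condition keeps the geodesic away from large flats.
- Minsky and Modami [MiMo] proved visibility for certain rays asymptotic to thick parts of strata. They also showed that a curve can be short on a WP geodesic without being short in the associated hyperbolic 3-manifold.

### New results

**Theorem A (no backtracking).** *There is $C=C(S)$ such that for all $x,y\in X$, every $z$ on the geodesic $[x,y]$, and every domain $U$,*
$$d_U(x,z)+d_U(z,y)\le d_U(x,y)+C .$$

Applied to subsegments, this shows that WP geodesics project to uniform unparametrized quasi-geodesics in every $\mathcal C(U)$. That is, they are hierarchy paths in the sense of [BHS].

**Theorem B (short curves).** *For every $\epsilon>0$ there is $K=K(S,\epsilon)$ with the following property. If $Z$ is a proper domain or an annulus and $d_Z(x,y)>K$, then the total length $\ell_{\partial Z}$ is less than $\epsilon$ at some point of $[x,y]$.*

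This is the form for segments of [Mo, Conjecture 1.3(1)]. Let $\mathcal{EL}(Y)$ be the space of minimal filling laminations of a domain $Y$. It is the Gromov boundary of $\mathcal C(Y)$ [Kl].

**Corollary 1.1.** *For every $\epsilon>0$ there is $\epsilon'>0$ with the following property. Let $\gamma$ be a bi-infinite WP geodesic with ending laminations $\lambda^\pm\in\mathcal{EL}(S)$, and let $M\cong S\times\mathbb R$ be the hyperbolic 3-manifold with these ending laminations. If a curve $\alpha$ has length less than $\epsilon'$ in $M$, then $\inf_t\ell_\alpha(\gamma(t))<\epsilon$.*

This is part (2) of the Short Curves Conjecture [BMM1, Conjecture 1.8]. Part (1) is the converse implication, which is false by [MiMo].

Below, a *ray* is a unit speed geodesic $r:[0,\infty)\to X$. Call a domain $Y$ *infinite* for $r$ if $\pi_Y\circ r$ is unbounded, and call $r$ *filling* if $S$ is infinite. These notions depend only on the point $r(\infty)$ of the CAT(0) boundary $\partial X$. Let $\partial_fX$ be the set of endpoints of filling rays.

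**Theorem C (the boundary).** *Every ray $r$ has an infinite domain, and its infinite domains $Y_1,\dots,Y_k$ are pairwise disjoint. For each $i$, the projection $\pi_{Y_i}r(t)$ converges to a point of $\mathcal{EL}(Y_i)$, and $\ell_{\partial Y_i}(r(t))\to0$. Moreover, $r$ is asymptotic to a product of filling rays in the spaces $X(Y_i)$, traversed with speeds $a_i>0$. This gives a bijection*
$$\partial X\;\cong\bigsqcup_{\{Y_1,\dots,Y_k\}}\partial_fX(Y_1)\times\dots\times\partial_fX(Y_k)\times\{a\in\mathbb R_{>0}^k:\ |a|=1\},$$
*where the union is over nonempty families of pairwise disjoint domains.*

**Corollary 1.2** ([BMM1, Conjecture 1.9]). *If no curve has length tending to zero along a WP geodesic ray in $\mathcal T$, then the ending lamination of the ray fills $S$.*

**Theorem D.** *Let $r$ be a filling ray with lamination $\lambda\in\mathcal{EL}(S)$.*

1. *(Visibility.) If $r'$ is any ray other than a filling ray with lamination $\lambda$, then a bi-infinite geodesic in $\mathcal T$ joins $r'(\infty)$ to $r(\infty)$. In particular, any two distinct points of $\mathcal{EL}(S)$ are the ending laminations of a WP geodesic.*
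2. *(Uniqueness.) If $\limsup_{t\to\infty} d_S(r(0),r(t))/\log t=\infty$, then every filling ray with lamination $\lambda$ is asymptotic to $r$.*

Section 6 gives two further applications. Nearest point projection to a stratum agrees with subsurface projection up to bounded error. We also determine exactly which filling pairs of strata have a bounded bottleneck; in particular, the bottleneck conjecture of [MiMo] needs an extra hypothesis.

Theorem A makes no claim about annuli. We do not describe the topology of $\partial X$ or classify the fibres of $\partial_fX\to\mathcal{EL}(S)$. Examples of Brock announced in [BMM1] indicate that these fibres need not be points.

### The idea

Theorem A is proved by a maximum principle. Take a point $z\in[x,y]$ as far as possible from its gate $g$, the coarse median of $x,y,z$. Choose a smallest stratum close to both $z$ and $g$. It is a slice $P\times\{v_0\}$ of a convex product $P\times N\subset X$.

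As $z$ moves along the geodesic, its gate is trapped near a convex set $\{w_0\}\times N$. The distance to that set is therefore a convex function with an approximate interior maximum. This contradicts strict convexity of the squared distance in $P$. The argument never compares the duration of an excursion with its size, which is why the resulting bound is uniform.

## 2. Background

A *subsurface* is a domain or an annulus, up to isotopy. Its boundary $\partial Y$ is the multicurve formed by its nonperipheral boundary curves; for an annulus this is the core. A multicurve *cuts* $Y$ if it cannot be isotoped off $Y$. Two subsurfaces *overlap* if the boundary of each cuts the other. If $V,W$ are domains and $\partial V$ does not cut $W$, then $W\subseteq V$ or $W$ is disjoint from $V$.

Unless stated otherwise, constants depend only on $S$. "Near" means within distance $O(1)$. We write $a\preceq b$ if $a\le Cb+C$ for such a constant $C$, and $a\asymp b$ if $a\preceq b\preceq a$. We use standard CAT(0) and hyperbolic geometry [BH] freely.

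### 2.1. The Weil–Petersson metric

**(W1)** [Ma, DW, Wo1, Ya] The space $X$ is a complete CAT(0) space. For a multicurve $\sigma$, the closed stratum $X_\sigma=\{\ell_\sigma=0\}$ is convex. It is isometric to the $\ell^2$-product of the spaces $X(Y)$, over the domains $Y$ that are components of $S\setminus\sigma$. We set $X_\emptyset=X$. The curves pinched at an interior point of $[x,y]$ are exactly those pinched at both $x$ and $y$ (*non-refraction*).

**(W2)** [Wo2] We have $d(x,X_\sigma)\le(2\pi\ell_\sigma(x))^{1/2}$, and the gradient of $\ell_\alpha$ is bounded in terms of an upper bound for $\ell_\alpha$. Hence, given $B,\eta>0$, there is $\kappa>0$ such that $\ell_\alpha(x)\le B$ and $d(x,y)\le\kappa$ imply $\ell_\alpha(y)\le\ell_\alpha(x)+\eta$.

**(W3)** [Wo2, §1.2] Let $\mathbb P_\alpha(p)=\sum_{\tilde\alpha}e^{-2\operatorname{dist}(\tilde p,\tilde\alpha)}$, summed over the lifts of the geodesic $\alpha$ to $\mathbb H^2$. For a harmonic Beltrami differential $\mu$, the Hessian $\operatorname{Hess}\ell_\alpha(\mu,\mu)$ lies between two universal positive multiples of $\int|\mu|^2\,\mathbb P_\alpha\,dA$. In particular, $\ell_\alpha$ is convex on $\mathcal T$.

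### 2.2. Subsurface projections

For $x\in X$, choose a Bers pants decomposition containing the pinched curves, with shortest transversals to the unpinched ones. Its projections define $\pi_Y(x)$ for every domain $Y$, and for every annulus whose core is not pinched. Put $d_Y(\cdot,\cdot)=\operatorname{diam}(\pi_Y(\cdot)\cup\pi_Y(\cdot))$, and let $[x,y]_U$ denote a geodesic in $\mathcal C(U)$ from $\pi_Ux$ to $\pi_Uy$. If $\ell_\alpha(x)\ge\eta>0$, then one of the chosen curves crosses $\alpha$ and has length bounded in terms of $\eta$.

There is a constant $E$ for which the following standard facts hold.

**(H1)** [MM1, MM2, Br] For each domain $U$, the graph $\mathcal C(U)$ is $E$-hyperbolic and $d_U(x,y)\le E\,d(x,y)+E$. A multicurve that cuts a subsurface $Y$ has projection of diameter at most $E$. If a curve $\beta$ cuts $Y$ and $\ell_\beta(x)\le B$, then $d_Y(x,\beta)$ is bounded in terms of $B$.

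**(H2)** *Bounded geodesic image* [MM2]: if $V\subsetneq U$, $\partial V$ cuts $U$, and $d_V(x,y)>E$, then $[x,y]_U$ passes within $E$ of $\pi_U(\partial V)$. *Behrstock's inequality* [Be]: if $U$ and $V$ overlap, then $\min\{d_U(x,\partial V),d_V(x,\partial U)\}\le E$.

**(H3)** *Distance formula* [MM2, Br]. Put $[a]_K=a$ if $a\ge K$, and $[a]_K=0$ otherwise. For each sufficiently large $K$, with constants depending on $K$,
$$d(x,y)\asymp\sum_{U\text{ a domain}}[d_U(x,y)]_K .$$

**(H4)** *Restriction* [Be, BKMM]. For each domain $W$ there is a map $\Pi_W:X\to X(W)$ with $d_U(x,\Pi_Wx)\le E$ for all domains $U\subseteq W$. On $X_{\partial W}$ we take it to be the factor projection. By (H3), it is coarsely Lipschitz.

**(H5)** *Medians* [BeM, BHS]. For $x,y,z\in X$ there is $m(x,y,z)\in X$ whose projection to each domain $U$ lies within $E$ of each of $[x,y]_U$, $[y,z]_U$ and $[z,x]_U$.

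**(H6)** *Passing up* [BHS, Lemma 2.5]. For each $K$ there is $N$ with the following property. If $N$ distinct proper domains $U_i$ satisfy $d_{U_i}(x,y)\ge E$, then $d_V(x,y)\ge K$ for some domain $V$ properly containing one of them.

If $a_U\le b_U+O(1)$ for all $U$ in some family, then $\sum[a_U]_{K'}\le2\sum[b_U]_K$ for a suitable $K'$. We call this use of (H3) *summing*.

For example, a point of $X_\sigma$ projects near $\pi_U(\sigma)$ in each domain $U$ cut by $\sigma$. The point $(\Pi_Yx)_Y\in X_\sigma$ projects near $\pi_Ux$ in every other domain. Summing gives, for large $K$,
$$d(x,X_\sigma)\asymp\sum_{U\text{ a domain cut by }\sigma}[d_U(x,\sigma)]_K. \tag{2.1}$$

**Lemma 2.1.** *Let $V$ be a subsurface with $d_V(p,q)>2E$. If $\partial V$ cuts a domain $U$, then $\pi_U(\partial V)$ is near $[p,q]_U$.*

*Proof.* If $V\subsetneq U$, this is bounded geodesic image. Otherwise $U$ and $V$ overlap. One of $p,q$ is more than $E$ from $\partial U$ in $\mathcal C(V)$. By Behrstock's inequality, that point is within $E$ of $\partial V$ in $\mathcal C(U)$. ∎

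**Lemma 2.2.** *Suppose a multicurve $\tau$ cuts a domain $W$. Then there is an essential curve $\beta$ of $W$ such that every domain $U\subseteq W$ cut by $\beta$ is also cut by $\tau$, with $d_U(\beta,\tau)=O(1)$.*

*Proof.* Put $\tau$ in minimal position and take an essential component $a$ of $\tau\cap W$. If $a$ is closed, let $\beta=a$. Otherwise let $\beta$ be a boundary curve, essential in $W$, of a regular neighbourhood of $a\cup\partial W$. A subdomain that can be isotoped off $a$ can be isotoped off $\beta$. Since $a$ and $\beta$ do not cross, their projections to a subdomain that both cut are near each other. ∎

## 3. Proof of Theorem A

### 3.1. Width and gates

For a domain $W$ and $p,q\in X$, put $\Delta_W(p,q)=d(\Pi_Wp,\Pi_Wq)$. Define the *width* of the pair in $W$ by
$$\rho_W(p,q)=\inf_\beta\ \max\{d(\Pi_Wp,X(W)_\beta),\ d(\Pi_Wq,X(W)_\beta)\},$$
where $\beta$ ranges over the essential curves of $W$. The width is large when no proper stratum of $X(W)$ is close to both points. It satisfies
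$$|\rho_W(p,q)-\rho_W(p',q')|\le\max\{\Delta_W(p,p'),\Delta_W(q,q')\}, \tag{3.1}$$
$$\rho_W(p,q)\le\Delta_W(p,q)+O(1), \tag{3.2}$$
$$\rho_W(p,q)\preceq d(p,X_\tau)+d(q,X_\tau)\quad\text{if }\tau\text{ cuts }W. \tag{3.3}$$
The first is the triangle inequality. For the second, let $\beta$ be a Bers curve of $\Pi_Wp$ and use (W2). For the third, take $\beta$ from Lemma 2.2 and apply (2.1) in $X(W)$ and in $X$.

Fix $x,y\in X$. The *gate* of a point $z$ is $g=m(x,y,z)$. In each domain $U$, the projection $\pi_Ug$ is near a closest point of $[x,y]_U$ to $\pi_Uz$. So if $z,z'$ have gates $g,g'$, hyperbolicity gives the following facts.

- **(a)** $d_U(g,g')\le d_U(z,z')+O(1)$. Summing, $\Delta_W(g,g')\preceq\Delta_W(z,z')$.
- **(b)** $d_U(z,g)\le d_U(z,z')+d_U(z',g')+O(1)$.
- **(c)** There is $K_0$ such that, if $d_U(g,g')>K_0$, then $d_U(z,z')>2E$, the geodesic $[z,z']_U$ passes near $\pi_Ug$, and the geodesics $[z,g]_U$ and $[z',g']_U$ are more than $3E$ apart.

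We take $K_0\ge2E$. The next lemma says that the gate of a wide pair can only move in the complement of $W$.

**Lemma 3.1.** *If a domain $V$ is not disjoint from $W$ and $d_V(g,g')>K_0$, then $\rho_W(z,g)\preceq\Delta_W(z,z')$.*

*Proof.* Either $\partial V$ cuts $W$, or $W\subseteq V$.

Suppose $\partial V$ cuts $W$. Take $\beta$ from Lemma 2.2 with $\tau=\partial V$, and let $U\subseteq W$ be a domain cut by $\beta$. Both $d_V(z,z')$ and $d_V(g,g')$ exceed $2E$. By Lemma 2.1, $\pi_U(\beta)$ is near both $[z,z']_U$ and $[g,g']_U$. With (a), this gives
$$\max\{d_U(z,\beta),\,d_U(g,\beta)\}\le d_U(z,z')+O(1).$$
Summing and using (2.1) in $X(W)$ proves the lemma in this case.

Suppose $W\subseteq V$. We claim that
$$d_U(z,g)\le d_U(z,z')+O(1)\quad\text{for every domain }U\subseteq V.$$
For $U=V$, this holds because $[z,z']_V$ passes near $\pi_Vg$. For $U\subsetneq V$, the geodesics $[z,g]_V$ and $[z',g']_V$ cannot both pass within $E$ of $\pi_V(\partial U)$, by (c). So $d_U(z,g)\le E$ or $d_U(z',g')\le E$, and in the second case we apply (b). This proves the claim. Summing over $U\subseteq W$ gives $\Delta_W(z,g)\preceq\Delta_W(z,z')$, and (3.2) finishes the proof. ∎

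### 3.2. The maximum principle

**Proposition 3.2.** *If $z\in[x,y]$, then $d(z,m(x,y,z))=O(1)$.*

Theorem A follows at once: by (H1) and (H5), $\pi_Uz$ is then near $[x,y]_U$ for every domain $U$.

*Proof.* Let $\gamma$ parametrize $[x,y]$ by arc length. Let $g(t)$ be the gate of $\gamma(t)$, and put
$$F(t)=d(\gamma(t),g(t)),\qquad D=\sup_tF(t).$$
Summing gives $F(t)\preceq\min\{d(\gamma(t),x),d(\gamma(t),y)\}$. So $D$ is finite, and $F=O(1)$ at the endpoints of $\gamma$.

Suppose the proposition fails. Then there is a sequence of geodesic segments with $D\to\infty$; call any such sequence *bad*. We suppress the index of the sequence. All points, times and multicurves below depend on it, $o(D)$ refers to the limit along it, and assertions hold for all large indices. Call a time $t$ *extremal* if $F(t)=D-o(D)$. Extremal times exist.

We prove the following statement by induction on $k=0,\dots,\xi$.

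> $(P_k)$ For every bad sequence and every extremal time $t$, there is a multicurve $\sigma$ with $k$ components such that $\gamma(t)$ and $g(t)$ both lie within $o(D)$ of $X_\sigma$.

The statement $(P_0)$ is trivial. When $k=\xi$, the stratum $X_\sigma$ is a point, so $(P_\xi)$ gives $F(t)=o(D)$. This is absurd, so the induction will prove the proposition.

Assume that $(P_k)$ holds for some $k<\xi$ and that $(P_{k+1})$ fails. After passing to a subsequence, we have a bad sequence, an extremal time $t$, and a fixed $\epsilon>0$ such that $z=\gamma(t)$ and $g=g(t)$ satisfy
$$\max\{d(z,X_{\sigma^+}),\,d(g,X_{\sigma^+})\}\ge3\epsilon D \tag{3.4}$$
for every multicurve $\sigma^+$ with $k+1$ components.

**Step 1: product coordinates.** Let $\sigma$ be given by $(P_k)$ at time $t$. Let $W_1,\dots,W_j$ be the domains among the components of $S\setminus\sigma$. Their complexities add up to $\xi-k\ge1$. Put
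$$\tau=\bigcup_i\partial W_i\subseteq\sigma,\qquad P=\prod_iX(W_i),\qquad \Pi=(\Pi_{W_i})_i:X\to P.$$
By (W1), $X_\tau=P\times N$, where $N$ is the product of the remaining factors and may be a point. Also $X_\sigma=P\times\{v_0\}$ for some $v_0\in N$.

Put $w=\Pi z$ and $w_0=\Pi g$. The map $\Pi$ is coarsely Lipschitz and restricts to the factor projection on $X_\tau$. Hence
$$d(z,(w,v_0))=o(D),\qquad d(g,(w_0,v_0))=o(D),\qquad d(w,w_0)=D+o(D). \tag{3.5}$$
Apply (3.4) to $\sigma^+=\sigma\cup\beta$, for every essential curve $\beta$ of $W_i$. With (3.5), this gives
$$\rho_{W_i}(z,g)\ge2\epsilon D\quad\text{for every }i. \tag{3.6}$$
We will use the two closed convex sets
$$H=\{w\}\times N,\qquad H_0=\{w_0\}\times N.$$

**Step 2: the gate stays close to $H_0$.** Fix a small $\delta\in(0,1)$, depending only on $\epsilon$ and $S$, and let
$$J=\{s:\ d(\gamma(s),H)\le\delta D\}.$$
By convexity and (3.5), $J$ is a closed interval containing $t$.

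For $s\in J$ we have $\Delta_{W_i}(z,\gamma(s))\preceq\delta D$, since $\Pi(H)=\{w\}$. By (a), also $\Delta_{W_i}(g,g(s))\preceq\delta D$. If $\delta$ is small enough, then (3.6) has two consequences for every $s\in J$. First, by (3.1),
$$\rho_{W_i}(\gamma(s),g(s))\ge\epsilon D\quad\text{for every }i. \tag{3.7}$$
Second, by Lemma 3.1,
$$d_V(g,g(s))\le K_0\quad\text{unless $V$ is disjoint from every }W_i. \tag{3.8}$$

By (3.7) and (3.2), $J$ contains neither endpoint of $\gamma$. So $J=[a,b]$, where $a<t<b$ and
$$d(\gamma(a),H)=d(\gamma(b),H)=\delta D. \tag{3.9}$$

The bound (3.8) applies to every domain cut by $\tau$. Thus (2.1) gives $d(g(s),X_\tau)\preceq d(g,X_\tau)=o(D)$. The bound also applies to every subdomain of each $W_i$, so $d(\Pi g(s),w_0)=O(1)$. Together these give
$$d(g(s),H_0)=o(D)\quad\text{uniformly for }s\in J. \tag{3.10}$$

**Step 3: the maximum spreads.** The function $f(s)=d(\gamma(s),H_0)$ is convex. By (3.10),
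$$f(s)\le F(s)+o(D)\le D+o(D)\quad\text{for }s\in J, \tag{3.11}$$
while (3.5) gives $f(t)=D+o(D)$. Reversing $\gamma$ if necessary, assume $t-a\le b-t$. For $s\in[a,t]$, the time $2t-s$ lies in $J$. Hence
$$f(s)\ge2f(t)-f(2t-s)\ge D-o(D)\quad\text{for }s\in[a,t]. \tag{3.12}$$
By (3.11) and (3.12), the time $a$ is extremal.

**Step 4: $\gamma(a)$ is close to $P\times N$.** Apply $(P_k)$ at time $a$. There is a multicurve $\sigma'$ with $k$ components such that $\gamma(a)$ and $g(a)$ lie within $o(D)$ of $X_{\sigma'}$. By (3.7) and (3.3), $\sigma'$ cuts none of the $W_i$.

In particular $\sigma'$ does not cross $\tau$, so $\sigma'\cup\tau$ is a multicurve that cuts no $W_i$. Pants decompositions of the $W_i$ extend it by $\xi-k$ new curves. It therefore has at most $k$ components, which forces $\tau\subseteq\sigma'$. So $\gamma(a)$ lies within $o(D)$ of a point $(w',v')\in P\times N$.

**Step 5: strict convexity.** By (3.9) and (3.11),
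$$d(w',w)=\delta D+o(D),\qquad d(w',w_0)\le D+o(D).$$
Let $(w'',v'')$ be the midpoint of $(w,v_0)$ and $(w',v')$. The CAT(0) inequality in $P$ gives
$$d(w'',w_0)^2\le\tfrac12d(w,w_0)^2+\tfrac12d(w',w_0)^2-\tfrac14d(w,w')^2\le\Big(1-\frac{\delta^2}4\Big)D^2+o(D^2).$$
By convexity of the metric, $\gamma(\frac{a+t}2)$ lies within $o(D)$ of $(w'',v'')$. Therefore
$$f\Big(\frac{a+t}2\Big)\le\Big(1-\frac{\delta^2}4\Big)^{1/2}D+o(D).$$
This contradicts (3.12) and completes the induction. ∎

## 4. Short curves

Fix a proper domain or an annulus $Z$, and put $f=d(\cdot,X_{\partial Z})$. We bound the progress in $\mathcal C(Z)$ of a geodesic far from the stratum, and then of a geodesic very close to it. The intermediate range is reduced to the second case by sliding the geodesic towards the stratum.

**Lemma 4.1.** *Suppose $f\ge\kappa>0$ on $[p,q]$.*

1. *We have $d_Z(p,q)\le C(\kappa)(d(p,q)+1)$.*
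2. *If $\min\{d_Z(p,z),d_Z(z,q)\}\le K$ for every $z\in[p,q]$, then $d_Z(p,q)\le2K+C(\kappa)$.*

*Proof.* For a domain, (1) is part of (H1). For an annulus, the core has length at least $\kappa^2/2\pi$ at each point of $[p,q]$. So at each point it is crossed by a curve of length at most $B(\kappa)$. By (W2), that curve has length at most $B(\kappa)+1$ on a ball of definite radius. By (H1), $\pi_Z$ has bounded diameter on this ball, and (1) follows.

Part (2) follows from (1), applied to short subsegments, and the connectedness of $[p,q]$. ∎

**Lemma 4.2.** *There is $R=R(S)\ge1$ such that, if $f\ge R$ on $[p,q]$, then $d_Z(p,q)=O(1)$.*

*Proof.* Suppose $z\in[p,q]$ satisfies both $d_Z(p,z)>2E$ and $d_Z(z,q)>2E$. Let $U$ be any domain cut by $\partial Z$. By Lemma 2.1, $\pi_U(\partial Z)$ is near both $[p,z]_U$ and $[z,q]_U$. By Theorem A, it is therefore near $\pi_Uz$. So $f(z)=O(1)$ by (2.1).

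Choose $R$ larger than this bound. Then no such $z$ exists, and Lemma 4.1(2) applies. ∎

**Lemma 4.3.** *If two intersecting curves $\alpha,\beta$ have length at most $B$ at a point of $\mathcal T$, then $\operatorname{Hess}\ell_\beta\le C(B)\operatorname{Hess}\ell_\alpha$ at that point.*

*Proof.* Parametrize a line $\tilde\alpha\subset\mathbb H^2$ by arc length from its closest point to $\tilde p$. Then $\operatorname{dist}(\tilde p,\tilde\alpha(s))$ differs from $\operatorname{dist}(\tilde p,\tilde\alpha)+|s|$ by at most a universal constant. So $\mathbb P_\alpha(p)$ is comparable, with universal multiplicative constants, to
$$\int_\alpha G(p,q)\,ds(q),\qquad\text{where }G(p,q)=\sum_{h\in\pi_1S}e^{-2\operatorname{dist}(\tilde p,h\tilde q)}.$$
The same holds for $\beta$.

Every $q\in\alpha$ is within $B$ of every $q'\in\beta$, so $G(p,q')\le e^{2B}G(p,q)$. By the collar lemma, $\ell_\alpha$ is bounded below in terms of $B$. Hence $\mathbb P_\beta\le C(B)\mathbb P_\alpha$ everywhere on the surface, and (W3) applies. ∎

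**Lemma 4.4.** *If $[p,q]\subset\mathcal T$, and both $f\ge\kappa>0$ and $\ell_{\partial Z}\le1$ hold on $[p,q]$, then $d_Z(p,q)\le C(\kappa)$.*

*Proof.* Let $\gamma$ parametrize $[p,q]$ by arc length, and put $h=\ell_{\partial Z}\circ\gamma$. At each time $t$, some component of $\partial Z$ has length at least $\kappa^2/(2\pi\xi)$. It is crossed by a curve $\beta_t$ whose length at $\gamma(t)$ is at most $B=B(\kappa)$. This curve cuts $Z$.

Put $u_t=\ell_{\beta_t}\circ\gamma$, and let $J_t$ be the interval on which $u_t\le B+1$. By (H1), $\pi_Z\gamma(J_t)$ has diameter bounded in terms of $\kappa$. By Lemma 4.3, there is $C_1=C_1(\kappa)$ such that $C_1h-u_t$ is convex on $J_t$.

The function $h$ is convex with values in $[0,1]$. So we can cut $[p,q]$ into at most $2C_1+2$ pieces, on each of which $h$ oscillates by less than $1/C_1$. It suffices to treat one piece, so assume that $[p,q]$ is such a piece.

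We claim that every $J_t$ contains an endpoint of $\gamma$. Otherwise $u_t=B+1$ at both ends of $J_t$. By convexity, one of these ends $c$ satisfies
$$C_1h(c)-(B+1)\ge C_1h(t)-u_t(t)\ge C_1h(t)-B.$$
Then $h(c)-h(t)\ge1/C_1$, a contradiction. So every $\pi_Z\gamma(t)$ is within a bounded distance of $\pi_Zp$ or of $\pi_Zq$, and Lemma 4.1(2) applies. ∎

**Proof of Theorem B.** Suppose $\ell_{\partial Z}\ge\epsilon$ on $[x,y]$. We bound $d_Z(x,y)$ in terms of $\epsilon$.

By (W2), choose $\kappa=\kappa(\epsilon)>0$ so that $f\le2\kappa$ implies $\ell_{\partial Z}<\min\{\epsilon,1\}$. Then $f>2\kappa$ on $[x,y]$. Move $x$ and $y$ slightly into $\mathcal T$, preserving this inequality. By Lemma 4.1(1), this changes $d_Z(x,y)$ by a bounded amount.

Since $f$ is convex, we can cut $[x,y]$ into at most $2R/\kappa+4$ pieces of two types. On a piece of the first type $f\ge R$, and Lemma 4.2 applies. On a piece $[p,q]$ of the second type,
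$$c\le f\le c+\kappa\quad\text{for some }c\in[2\kappa,R].$$

In the second case, move $p$ and $q$ a distance $c-\kappa$ towards their nearest points in $X_{\partial Z}$, obtaining $p'$ and $q'$. By non-refraction, $[p',q']\subset\mathcal T$. We have $f\le2\kappa$ at $p'$ and $q'$, hence on all of $[p',q']$. Every point of $[p',q']$ is within $c-\kappa$ of $[p,q]$, so also $f\ge\kappa$ on $[p',q']$. Thus Lemma 4.4 bounds $d_Z(p',q')$.

The segments $[p,p']$ and $[q,q']$ have length at most $R$, and $f\ge\kappa$ on them. So Lemma 4.1(1) bounds $d_Z(p,p')$ and $d_Z(q,q')$. Adding up over the pieces bounds $d_Z(x,y)$. ∎

Recall from [BMM1] that the *ending lamination* of a geodesic ray in $\mathcal T$ is the union of two kinds of laminations. These are the curves whose lengths tend to zero, and the supports of the projective limits of sequences of distinct Bers curves along the ray.

**Proof of Corollary 1.1.** We use the following consequence of the length bounds of Minsky and Brock–Canary–Minsky [Mi, BCM]; see [BBCM, §2]. For each $K'$ there is $\epsilon'$ such that any curve $\alpha$ of length less than $\epsilon'$ in $M$ lies in $\partial Z$ for a subsurface $Z$ with $d_Z(\lambda^-,\lambda^+)>K'$.

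There are Bers curves $\beta_n^\pm$ at points $\gamma(t_n^\pm)$ that converge projectively to measures supported on $\lambda^\pm$. Their Hausdorff limits contain $\lambda^\pm$. So for large $n$ they cut $Z$, and $d_Z(\beta_n^\pm,\lambda^\pm)=O(1)$. By (H1), $d_Z(\gamma(t_n^-),\gamma(t_n^+))\ge K'-O(1)$. Take $K'$ large and apply Theorem B. ∎

## 5. The boundary

**Proof of Theorem C.** Let $r$ be a ray. By Theorem A, for $s\le t$ and every domain $U$,
$$d_U(r(0),r(s))+d_U(r(s),r(t))\le d_U(r(0),r(t))+C. \tag{5.1}$$
So if $U$ is infinite, the Gromov products of $\pi_Ur(s)$ and $\pi_Ur(t)$ tend to infinity. Hence $\pi_Ur(t)$ converges to a point of $\partial\mathcal C(U)=\mathcal{EL}(U)$.

*An infinite domain exists.* Suppose that $b(U)=\sup_td_U(r(0),r(t))$ is finite for every $U$. By (H3), $b$ is an unbounded function of $U$. Let $c$ be the largest integer such that $b$ is unbounded on the domains of complexity $c$. Infinitely many of these domains have $b(U)>E+C$. By (5.1), each of them satisfies $d_U(r(0),r(t))\ge E$ for all large $t$. By (H6), $b$ is then unbounded on domains of complexity greater than $c$. This is a contradiction.

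*Boundaries are pinched.* Let $Y\ne S$ be infinite. Theorem B, applied to segments far out on $r$, gives times $t_n\to\infty$ with $\ell_{\partial Y}(r(t_n))\to0$. So the nonnegative convex function $d(r(t),X_{\partial Y})$ tends to zero. By (W2), $\ell_{\partial Y}(r(t))\to0$.

By (H1), no domain cut by $\partial Y$ is infinite. So if $Y$ and $Y'$ are distinct infinite domains, neither boundary cuts the other domain. Hence they are disjoint.

*The product decomposition.* Put $\sigma=\bigcup_i\partial Y_i$. Then $d(r(t),X_\sigma)\to0$, so $r$ is asymptotic to a ray in the closed convex set $X_\sigma$. In each factor $X(Y)$ of $X_\sigma$, this ray is either constant or a ray traversed with constant positive speed.

In the factor $X(Y_i)$ it is a filling ray, since $Y_i$ is infinite. In any other factor $X(Y)$ it is constant. Indeed, otherwise some subdomain of $Y$ would be infinite, by the existence statement applied to $X(Y)$.

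Conversely, any data on the right-hand side of the stated bijection define a ray in $X_\sigma$, constant in the other factors, whose infinite domains are exactly the $Y_i$. Two such product rays are asymptotic exactly when their domains, speeds and factor endpoints agree. ∎

**Proof of Corollary 1.2.** An inextendible geodesic ray of finite length in $\mathcal T$ pinches a curve, so the ray has infinite length. By Theorem C it has no proper infinite domain, so it is filling. Its Bers curves converge in $\mathcal C(S)$ to some $\lambda\in\mathcal{EL}(S)$. By [Kl, Theorem 1.4], all their projective limits are supported on $\lambda$. Hence the ending lamination is $\lambda$. ∎

This proof also shows that the lamination of a filling ray is its ending lamination in the sense of [BMM1].

**Lemma 5.1.** *For each $C_1$ there is $L$ with the following property. If $\pi_Sp$ and $\pi_Sq$ lie within $C_1$ of $[x,y]_S$ and $d_S(p,q)\ge L$, then*
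$$d(p,[x,y])\le L\,(d(p,q)+1).$$

*Proof.* Here constants may depend on $C_1$. Exchange $x$ and $y$ if necessary, so that $p$ comes before $q$ along $[x,y]_S$. By Theorem A, there is $z\in[x,y]$ that projects near the point of $[x,y]_S$ halfway between them. We claim that, if $L$ is large,
$$d_U(p,z)\le d_U(p,q)+O(1)\quad\text{for every domain }U.$$
Summing then proves the lemma.

The claim is clear if $U=S$, if $d_U(p,z)\le E$, or if $d_U(z,q)\le E$. In the remaining case, $\partial U$ is near both $[p,z]_S$ and $[z,q]_S$, so it is near $\pi_Sz$. It is therefore far from $[x,p]_S$ and $[q,y]_S$, which gives $d_U(x,p)\le E$ and $d_U(q,y)\le E$. By Theorem A,
$$d_U(p,z)\le d_U(x,z)+E\le d_U(x,y)+O(1)\le d_U(p,q)+O(1).\qquad∎$$

**Proof of Theorem D.** We may assume that all rays start at the same point $o$.

(1) The path $\pi_Sr'$ is bounded or converges to a point other than $\lambda$. So the Gromov products of $\pi_Sr(n)$ and $\pi_Sr'(n)$ at $\pi_So$ are bounded. Any fixed point sufficiently far out on $r$ therefore projects near $[r(n),r'(n)]_S$ for all large $n$. Apply Lemma 5.1 to two such points. We obtain points $z_n\in[r(n),r'(n)]$ in a fixed closed ball $\mathcal B$.

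The functions $h_n=d(\cdot,r(n))+d(\cdot,r'(n))-2n$ decrease to the sum $h=b+b'$ of the Busemann functions of $r$ and $r'$. For every $x\in X$,
$$h(z_n)\le h_n(z_n)\le h_n(x)\to h(x).$$
So $\inf_{\mathcal B}h=\inf_Xh$. In a complete CAT(0) space, a decreasing sequence of nonempty bounded closed convex sets has nonempty intersection [Ba, §2.1]. Hence the convex function $h$ attains its minimum at some point $z$.

Let $c$ and $c'$ be the rays from $z$ asymptotic to $r$ and $r'$. Since $b(c(s))=b(z)-s$, minimality gives $b'(c(s))\ge b'(z)+s$. Also $b'(c'(t))=b'(z)-t$. As $b'$ is 1-Lipschitz, $d(c(s),c'(t))\ge s+t$. So $c\cup c'$ is a geodesic line.

The projection of this line to $\mathcal C(S)$ is unbounded, so the line lies in no proper stratum. By non-refraction it lies in $\mathcal T$. The last assertion of (1) follows because every point of $\mathcal{EL}(S)$ is the ending lamination of a ray [BMo, Lemma 2.12].

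(2) Let $r'\ne r$ be a filling ray from $o$ with lamination $\lambda$. By convexity, there is $\eta>0$ with $d(r(t),r'(t))\ge2\eta t$ for large $t$. Since $|s-t|\le d(r(t),r'(s))$, this gives $d(r(t),r'(s))\ge\eta t$ for all $s$.

Any given point of $r$ projects near $[o,r'(n)]_S$ once $n$ is large. So by Lemma 5.1, if $t<t'$ are large and $d_S(r(t),r(t'))\ge L$, then $\eta t\le L(t'-t+1)$. Thus, for large $t$, the path $\pi_Sr$ has diameter at most $L$ on the interval $[t,(1+\frac{\eta}{2L})t]$. It follows that $d_S(o,r(t))$ grows at most logarithmically in $t$, contrary to the hypothesis. ∎

## 6. Two applications to strata

**Proposition 6.1.** *Let $\operatorname{pr}:X\to X_\sigma$ be the nearest point projection. Then $\operatorname{pr}(x)$ lies within a uniformly bounded distance of $(\Pi_Yx)_Y\in X_\sigma$.*

*Proof.* We may assume $\sigma\neq\emptyset$. Put $p=\operatorname{pr}(x)$. By (H3), it suffices to bound $d_U(x,p)$ for each domain $U$ not cut by $\sigma$.

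The Dehn twists about the curves of $\partial U$ preserve $X_\sigma$, so they commute with $\operatorname{pr}$. Their common fixed set is $X_{\partial U}$. Hence $\operatorname{pr}$ maps $X_{\partial U}$ to $X_{\partial U}\cap X_\sigma$. By the product structure, it preserves the $X(U)$-coordinate there.

The map $\operatorname{pr}$ is 1-Lipschitz and sends all of $[x,p]$ to $p$. So every $z\in[x,p]$ within $R$ of $X_{\partial U}$ satisfies $d_U(z,p)=O(1)$. Now apply Lemma 4.2 to the part of $[x,p]$ before the first such $z$, or to all of $[x,p]$ if there is none. ∎

Minsky and Modami conjectured that if two multicurves fill $S$, then some compact set meets every geodesic joining their strata [MiMo, Conjecture 1.1]. There is an obstruction to this. For bounded sets in place of compact ones, it is the only obstruction.

**Proposition 6.2.** *Let $\omega,\omega'$ be multicurves that together fill $S$. Let $\mathcal U$ and $\mathcal V$ be the sets of domains not cut by $\omega$ and by $\omega'$, respectively. Some bounded set meets every geodesic from $X_\omega$ to $X_{\omega'}$ if and only if no $U\in\mathcal U$ is disjoint from any $V\in\mathcal V$. When $\xi\ge4$, this condition fails for some filling pair of curves.*

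*Proof.* Assume the condition and fix $o\in X$. Constants may now depend on $o,\omega,\omega'$. The projections of $\omega$ and $\omega'$ to domains, where defined, are near those of $o$.

Let $U\in\mathcal U$ and $V\in\mathcal V$. Since the multicurves fill, $\omega'$ cuts $U$, $\omega$ cuts $V$, and neither domain contains the other. So $U$ and $V$ overlap. As $\partial V$ does not cross $\omega'$, the projection $\pi_U(\partial V)$ is near $\pi_Uo$. Likewise $\pi_V(\partial U)$ is near $\pi_Vo$. Put
$$a(z)=\sup_{U\in\mathcal U}d_U(o,z),\qquad b(z)=\sup_{V\in\mathcal V}d_V(o,z),$$
with $\sup\emptyset=0$. These functions are coarsely Lipschitz. By Behrstock's inequality, $\min\{a,b\}$ is bounded.

If $x\in X_\omega$ and $y\in X_{\omega'}$, then $b(x)$ and $a(y)$ are bounded. By connectedness, $a$ and $b$ are both bounded at some $z\in[x,y]$. Any domain $Y\notin\mathcal U\cup\mathcal V$ is cut by both multicurves, so $d_Y(o,z)$ is bounded by Theorem A. By (H3), $d(o,z)$ is bounded.

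Conversely, suppose $U\in\mathcal U$ and $V\in\mathcal V$ are disjoint. Take pseudo-Anosov maps $\phi$ supported on $U$ and $\psi$ supported on $V$, and a point $o\in X_{\partial U\cup\partial V}$. By the product structure, the distance from $o$ to $[\phi^no,\psi^no]$ tends to infinity. Fix $x$ and $y$ in the open strata of $\omega$ and $\omega'$. The geodesics $[\phi^nx,\psi^ny]$ join these strata and stay within a fixed distance of $[\phi^no,\psi^no]$. So they eventually miss any bounded set.

Finally, let $\xi\ge4$. There are disjoint domains $U,V$ of complexity one, each cut off by a single separating curve, with $\partial U\ne\partial V$. Let $U^c$ and $V^c$ be the complementary domains. Choose curves $\omega\subset U^c$ and $\omega'\subset V^c$ with $d_{U^c}(\omega,\partial V)$ and $d_{V^c}(\omega',\partial U)$ large.

Then $\omega'$ cuts $U^c$ and is disjoint from $\partial V$, so $d_{U^c}(\omega,\omega')$ is large. Likewise $d_{V^c}(\omega,\omega')$ is large. Every curve cuts $U^c$ or $V^c$, so by (H1) no curve is disjoint from both $\omega$ and $\omega'$. Thus the pair fills $S$, while $U\in\mathcal U$ and $V\in\mathcal V$ are disjoint. ∎
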